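\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcounter{thecounter}
\numberwithin{thecounter}{section}
\newtheorem{thm}[thecounter]{Theorem}
\newtheorem{prop}[thecounter]{Proposition}
\newtheorem{lemma}[thecounter]{Lemma}
\newtheorem{cor}[thecounter]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thecounter]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\dT}{\breve T}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\map}{\operatorname{map}}

\begin{document}
\title[Finite loop spaces with faithful representations]{A finite loop space with a faithful representation is a compact Lie group}
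\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 55P35; Secondary: 55R35, 55R37, 55R40}

\begin{abstract}
We prove that a finite loop space is equivalent to a compact Lie group if and only if it admits a monomorphism to a unitary group. It is also equivalent to ask for a smooth action on a closed manifold whose Miller--Morita--Mumford classes generate the rational cohomology of the classifying space up to a finite extension. More generally, every connected finite loop space has a largest Lie quotient, and all vector bundles over its classifying space and all Miller--Morita--Mumford classes of its smooth actions come from this quotient. These results cannot be seen at any one prime, and the proof passes through the Chebotarev density theorem.
\end{abstract}

\maketitle

\section{Introduction}

The central problem about finite loop spaces has always been to find out what separates them from compact Lie groups. The two classes differ in homotopy type \cite{HR69}, the $3$-sphere alone carries uncountably many loop structures \cite{Re71}, and Andersen--Bauer--Grodal--Pedersen \cite{ABGP} showed that the difference survives rationalization. On the other hand, every finite loop space is homotopy equivalent to a smooth manifold \cite{BKNP}. Andersen--Grodal \cite{AG09} proved the maximal torus conjecture \cite{Wi74}, which recognizes the Lie groups from the inside, as the finite loop spaces containing a maximal torus.

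Among compact topological groups, the Lie groups are classically recognized from the outside. By theorems of von Neumann and Bochner--Montgomery, they are the ones which act faithfully on a finite dimensional vector space, or faithfully and smoothly on a closed manifold. In this paper we prove homotopy theoretic forms of both statements. In particular the rational conjecture disproved in \cite{ABGP} holds, and holds integrally, for all homotopy subgroups of compact Lie groups.

To state the results we need some terminology. A \emph{finite loop space} $X$ is a connected pointed space $BX$ whose loop space $X$ is homotopy equivalent to a finite complex. We say that $X$ is \emph{Lie} if $BX\simeq BG$ for a compact Lie group $G$. A \emph{monomorphism} $X\to U(n)$, or \emph{faithful representation}, is a map $BX\to BU(n)$ whose homotopy fiber is homotopy equivalent to a finite complex. A \emph{smooth action} of $X$ on a closed oriented $d$-manifold $M$ is a map $BX\to B\mathrm{Diff}^+(M)$, that is, a smooth oriented bundle $\pi\colon E\to BX$ with fiber $M$. Its \emph{Miller--Morita--Mumford classes} are the fiber integrals
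$$\kappa_c=\pi_!\,c(T_\pi)\in H^*(BX;\Q),\qquad c\in H^*(BSO(d);\Q),$$
where $T_\pi$ is the vertical tangent bundle. A ring is \emph{finite} over a subring if it is finitely generated as a module over it.

\begin{thm}\label{main}
The following conditions on a finite loop space $X$, not necessarily connected, are equivalent.
\begin{enumerate}
\item $X$ is Lie.
\item $X$ admits a monomorphism to some $U(n)$.
\item $H^*(BX;\Q)$ is finite over the subring generated by the Chern classes of some complex vector bundle over $BX$.
\item $H^*(BX;\Q)$ is finite over the subring generated by the classes $\kappa_c$ of some smooth action of $X$.
\item There is a fibration $E\to BX$, with fiber a finite complex, such that $H^*(BX;\Q)\to H^*(E;\Q)$ is injective and $H^*(E;\Q)$ is finite over the subring generated by $H^2(E;\Q)$.
\end{enumerate}
\end{thm}

A maximal torus is the special case $E=BT$ of (5). We use the results of \cite{AGMV,AG09} and do not reprove them. Their $p$-adic theory points in the direction opposite to Theorem~\ref{main}. Every connected $p$-compact group has a faithful unitary representation \cite{AGMV,AG09}, and Cantarero--Castellana \cite{CC17} showed that every finite loop space has one after completion at any prime. By Theorem~\ref{main}, an integral one exists only for Lie groups.

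The closest earlier integral results known to us concern loop spaces in the genus of a given Lie group. See Rector \cite{Re71} and McGibbon \cite{Mc78} for $S^3$, and Notbohm--Smith \cite{NS90} and Notbohm \cite{No93} for the maximal tori and $K$-theory of such fake Lie groups.

Now let $X$ be connected. Then $A=H^*(BX;\Q)$ is a polynomial algebra on generators of dimensions $2d_1,\dots,2d_r$, where $r$ is the rank of $X$. We grade $A$ by half the dimension. By Dwyer--Wilkerson \cite{DW94}, the $p$-completion $BX_p$ has a maximal torus $K(L_p,2)\to BX_p$ and a Weyl group $W_p$, which acts on $\ft_p=L_p\otimes\Q$ as a reflection group of order $d_1\cdots d_r$. Writing $S_p=\Sym(\ft_p^*)$, we have
$$A\otimes\Q_p=S_p^{W_p}.$$
The counterexample in \cite{ABGP} exists because $W_p$ can vary with $p$. The next theorem, from which we deduce Theorem~\ref{main}, shows that vector bundles and smooth actions detect only a part of $X$ which does not vary.

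\begin{thm}\label{quotient}
For every connected finite loop space $X$ there are a compact connected Lie group $G$ and a map $q\colon BX\to BG$, injective on rational cohomology, with the following properties.
\begin{enumerate}
\item[(a)] For every compact Lie group $H$, composition with $q$ is a bijection $[BG,BH]\to[BX,BH]$.
\item[(b)] The classes $\kappa_c$ of every smooth action of $X$ lie in $q^*H^*(BG;\Q)$.
\item[(c)] For every $p$, the Weyl group of $G$ is a direct factor of the $\Q_p$-reflection group $(W_p,\ft_p)$. If $G$ has rank $r$, then $q$ is a homotopy equivalence.
\end{enumerate}
\end{thm}

By (a), $BX$ and $BG$ have the same real and complex vector bundles. Together with the theorem of Jackowski--Oliver \cite{JO96}, this identifies the Grothendieck group of complex vector bundles over $BX$ with the representation ring $R(G)$.

\begin{cor}\label{none}
Suppose that $X$ is a connected finite loop space which is not Lie and that $(W_p,\ft_p)$ is irreducible for some $p$, or that $X$ is the loop space of rank $66$ in \cite[Thm.~1.1]{ABGP}. Then every vector bundle over $BX$ is trivial, and every smooth action of $X$ has $\kappa_c=0$ in positive degrees.
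\end{cor}

The group $G$ is built from the following notion. Call a monic homogeneous polynomial $P\in A[u]$, with $u$ of degree one, \emph{split} if for every prime $p$ it is a product in $S_p[u]$ of factors $u-\lambda$ with $\lambda\in\ft_p^*$. The first step, carried out one prime at a time, produces split polynomials.

\begin{prop}\label{local}
Let $E\to BX$ be a fibration whose fiber is a connected finite complex, and let $x\in H^2(E;\Q)$. Then $hP(x)=0$ for some split polynomial $P$ and some nonzero $h\in A$.
\end{prop}

The second step uses all primes at once. Fix an algebraic closure of $\Frac A$, and let $V$ be the $\Q$-vector space spanned in it by the roots of all split polynomials. Let $\cF=(\Frac A)(V)$ and $W=\Gal(\cF/\Frac A)$.

\begin{prop}\label{global}
The group $W$ is finite. For each $p$ there is an embedding $\cF\to\Frac S_p$ over $A$, and the following hold.
\begin{enumerate}
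\item[(a)] The embedding identifies $V\otimes\Q_p$ with a $W_p$-stable subspace of $\ft_p^*$ containing $(\ft_p^*)^{W_p}$. The group $W_p$ acts on it through a surjection $W_p\to W$.
\item[(b)] $\Sym(V)$ embeds in $\cF$, and $A'=\Sym(V)^W$ is a subring of $A$.
\item[(c)] There is a $W$-stable lattice $\Pi\subset V$ such that $\Pi\otimes\Z_p=L_p^*\cap(V\otimes\Q_p)$ for all $p$.
\end{enumerate}
\end{prop}

The group $G$ will have Weyl group $W$ and weight lattice $\Pi$.

Several of the ideas have a history. Obtaining a Weyl group as a Galois group over the cohomology ring goes back to Adams--Wilkerson \cite{AW80}, who work at a single prime. The proof of Proposition~\ref{local} uses derivations in the manner of Ax \cite{Ax71}, and its conclusion resembles the rigidity of formal tori \cite{Ch08}. The proof of Theorem~\ref{quotient}(b) is modelled on the rigidity argument of Atiyah--Hirzebruch \cite{AH70}. For the relation between the classes $\kappa_c$ and genuine torus actions see \cite{RW18}.

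\section{Proofs}

We begin by collecting what we need about $p$-compact groups. For $R=\Z$ or $\Z_p$, an \emph{$R$-root datum} is a finite $R$-reflection group $(W,L)$ together with a rank one submodule $Rb_\sigma\supseteq\im(1-\sigma)$ of $L$ for each reflection $\sigma$, such that $w(Rb_\sigma)=Rb_{w\sigma w^{-1}}$. For $R=\Z_p$ with $p$ odd, necessarily $Rb_\sigma=\im(1-\sigma)$. The $\Z$-root data classify compact connected Lie groups, compatibly with $p$-completion \cite{AG09}.

\begin{thm}\label{known}
Let $N$ and $Y$ be connected $p$-compact groups.
\begin{enumerate}
\item[(a)] Every homomorphism from a $p$-compact torus to $Y$ factors, up to conjugacy, through the maximal torus \cite{DW94}.
\item[(b)] Let $BN\to B\to B'$ be a fibration with $B'$ connected. Then $[B',BY]$ maps bijectively onto the set of classes in $[B,BY]$ which are null on the maximal torus of $N$.
\item[(c)] Connected $p$-compact groups are classified by their $\Z_p$-root data, and every isomorphism of root data is induced by an equivalence compatible with the maximal tori. Moreover $BY\simeq BH_p\times BZ$, where $H$ is a compact connected Lie group and $Z$ is a product of $p$-compact groups whose Weyl groups are irreducible and not defined over $\Q$ \cite{AGMV}, \cite[Thms.~1.1 and 1.2]{AG09}.
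\item[(d)] If $p$ does not divide the order of the Weyl group of $Y$, then $H^*(BY;\Z_p)=\Sym(L_Y^*)^{W_Y}$.
\end{enumerate}
\end{thm}

Part (b) is the Zabrodsky lemma \cite[Prop.~3.5]{Dw96} combined with two facts: a map $BN\to BY$ which is null on the maximal torus is null \cite[Thm.~6.1]{Mo96}, and $\map(BN,BY)_0\simeq BY$ \cite{DW95}. Part (d) follows from (c) and \cite{CE74}.

We also need the following standard gluing lemma, cf.~\cite{JMO95}.

\begin{lemma}\label{glue}
Let $X$ and $Y$ be connected finite loop spaces. Completion identifies $[BX,BY]$ with the set of families $(f_p)\in\prod_p[BX_p,BY_p]$ for which there is an algebra map $\varphi\colon H^*(BY;\Q)\to H^*(BX;\Q)$ with $f_p^*=\varphi\otimes\Q_p$ for all $p$.
\end{lemma}

\begin{proof}
Choose a rational equivalence $BY\to\prod_iK(\Z,2e_i)$, and let $\A_f$ be the ring of finite adeles. The arithmetic square \cite[VI.8.1]{BK72} presents $BY$ as the homotopy pullback of
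$$\textstyle\prod_iK(\Q,2e_i)\longrightarrow\prod_iK(\A_f,2e_i)\longleftarrow\prod_pBY_p.$$
Since $H^{\mathrm{odd}}(BX;\A_f)=0$, the space of maps from $BX$ to the middle term has simply connected components. So $[BX,BY]$ is the corresponding pullback of sets. Finally, $H^{2e}(BX;\A_f)$ embeds in $\prod_pH^{2e}(BX;\Q_p)$.
\end{proof}

Fix a prime $p$ for the moment and write $S=S_p$. Choose a basis $y_1,\dots,y_r$ of $L_p^*$, put $z_i=e^{y_i}-1$, and consider the rings
$$\Lambda=\Z_p[[z_1,\dots,z_r]]\ \subset\ \widehat S=\Q_p[[y_1,\dots,y_r]].$$
The derivations $\partial_i=\partial/\partial y_i=(1+z_i)\,\partial/\partial z_i$ preserve $\Lambda$.

\begin{lemma}\label{transc}
\begin{enumerate}
\item[(a)] The elements $y_1,\dots,y_r$ are algebraically independent over $\Frac\Lambda$.
\item[(b)] Let $r=1$, and let $a$ lie in a finite extension $k$ of $\Q_p$. If $e^{ay}\in k[[y]]$ is integral over $\Lambda$, then $a\in\Q_p$.
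\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $\sum_Ig_Iy^I=0$, a finite sum with $g_I\in\Lambda$. This is an identity of analytic functions of $w=1+z$ on the open unit polydisc around $1$, with $y=\log w$. Fix $w_0\in(1+p^2\Z_p)^r$. For every $p$-power torsion point $\zeta$ we have $\log(\zeta w_0)=\log w_0$. Hence the series
$$w\longmapsto\sum_I(\log w_0)^Ig_I(ww_0)$$
vanishes at all such $\zeta$. It has bounded coefficients, so it is zero, by the Weierstrass preparation theorem applied one variable at a time. Thus $\sum_I(\log w_0)^Ig_I=0$ for all $w_0$. Since $\log w_0$ ranges over an open subset of $\Z_p^r$, all $g_I$ vanish.

(b) Let $O$ be the ring of integers of $k$. Since $O[[z]]$ is normal, the minimal equation $f^n+b_1f^{n-1}+\dots+b_n=0$ of $f=e^{ay}$ over its fraction field has coefficients in $O[[z]]$, and $b_n\neq0$. Differentiate this equation with respect to $y$ and subtract $na$ times the equation itself. The result has lower degree in $f$, so all its coefficients vanish. In particular $\partial b_n=nab_n$. Thus $b_n$ is a nonzero multiple of $(1+z)^\alpha$ with $\alpha=na$, and the coefficients $\binom{\alpha}{m}$ are bounded.

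This forces $\alpha\in\Z_p$. Otherwise there is an integer $e_0\geq0$ with $v_p(\alpha-j)\leq e_0$ for all $j\in\Z$. For each $e\geq1$, the integers $j$ with $v_p(\alpha-j)>e-1$ lie in a single residue class modulo $p^e$. So for $s>e_0$,
$$v_p\binom{\alpha}{p^s}\leq(p^{s-1}+\dots+p^{s-e_0})-(p^{s-1}+\dots+1),$$
and the right hand side tends to $-\infty$.
\end{proof}

Let $\dT=L_p\otimes\Z/p^\infty$ be the discrete maximal torus. The map $B\dT\to K(L_p,2)$ is an $\F_p$-equivalence. The homotopy groups of the fiber of $BX\to BX_p$ are $\Z[1/p]$-modules, and $B\dT$ is $\Z[1/p]$-acyclic. Hence $B\dT\to BX_p$ lifts to a map $B\dT\to BX$. We have
$$H^*(B\dT;\Z_p)\otimes\Q=S,\qquad K^0(B\dT;\Z_p)=\Lambda,$$
and the lift induces the inclusion $A\subset S$.

We use the $p$-adic Chern character $K^0(-;\Z_p)\to\prod_j\big(H^{2j}(-;\Z_p)\otimes\Q\big)$, which is a natural ring homomorphism on connected spaces. For $B\dT$ it is the inclusion $\Lambda\subset\widehat S$. In particular,
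\begin{equation}\label{ch}
\text{the Chern character of every class in $K^0(BX)$ lies in $\Lambda$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{local}]
After scaling $x$ we may assume that $x=c_1(\ell)$ for a line bundle $\ell$. Let $F$ be the fiber. By the Serre spectral sequence, $B=H^{\mathrm{even}}(E;\Q)$ is finite over $A$. Let $P$ be the minimal polynomial of $x$ in $B\otimes_A\Frac A$, with $P=1$ if this ring is zero. Since $x$ is integral over the normal domain $A$, we have $P\in A[u]$. It generates the homogeneous ideal of those $Q\in A[u]$ for which $Q(x)$ is $A$-torsion, so it is homogeneous. It remains to show that $P$ splits at the given prime $p$.

Let $E_0\to B\dT$ be the pullback of $E$. Since $S$ is free over $A\otimes\Q_p$, comparing Serre spectral sequences gives
$$H^{\mathrm{even}}(E_0;\Z_p)\otimes\Q\cong B\otimes_AS.$$
The Serre spectral sequence for $K^*(E_0;\Z_p)$ has $E_2=\Z_p[y_1,\dots,y_r]\otimes K^*(F;\Z_p)$. It is a module over the collapsing spectral sequence for $B\dT$, and it converges strongly because its terms are finitely generated $\Z_p$-modules. Its $E_\infty$-term is finitely generated over $\Z_p[y_1,\dots,y_r]$, so $K^0(E_0;\Z_p)$ is finite over $\Lambda$. Hence $Q(\ell)=0$ for some monic $Q\in\Lambda[u]$. Applying the Chern character, we get
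\begin{equation}\label{relation}
Q(e^x)=0\qquad\text{in }\textstyle\prod_j(B\otimes_AS)_j.
\end{equation}

Let $P_1$ be an irreducible factor of $P$ over $\Frac S$. As $P$ is also the minimal polynomial of $x$ in the Artin ring $B\otimes_A\Frac S$, some prime of this ring contains $P_1(x)$. Its contraction to $B\otimes_AS$ is a minimal prime, and so is homogeneous. The quotient $C$ is a graded domain, finite over $S\subset C$, in which $P_1(x)=0$. We must show that the image of $x$ in $C$ lies in $\ft_p^*$.

The completion $\widehat C=\prod_jC_j$ is a domain, finite over $\widehat S$. So each $\partial_i$ extends uniquely to $\Frac\widehat C$, and the extension preserves $\Frac C$. For a suitable nonzero homogeneous $g\in S$, the derivation $g\partial_i$ preserves $C$. It is homogeneous, so it acts termwise on $\widehat C$. Therefore $\partial_ie^x=e^x\partial_ix$.

Let $\cK$ be the algebraic closure of $\Frac\Lambda$ in $\Frac\widehat C$. It is preserved by the $\partial_i$, and it contains $e^x$ by \eqref{relation}. Thus $a_i=\partial_ix$ lies in $\cK$. But $a_i$ also lies in $\Frac C$, so it is algebraic over $\Q_p(y_1,\dots,y_r)$. By Lemma~\ref{transc}(a) the $y_j$ are algebraically independent over $\cK$, hence over $\Q_p(a_i)$. It follows that $a_i$ is algebraic over $\Q_p$.

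The derivation $\sum y_i\partial_i$ agrees with the degree derivation on $S$, hence on $C$. So $x=\sum a_iy_i$, and \eqref{relation} becomes an identity in $k[[y_1,\dots,y_r]]$, where $k=\Q_p(a_1,\dots,a_r)$. Setting all variables except $y_i$ equal to zero and using Lemma~\ref{transc}(b), we conclude that $a_i\in\Q_p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{global}]
Let $P$ be split. Let $\cF_P$ be its splitting field over $\Frac A$, and let $V_P$ be the $\Q$-span of its roots. For each $p$, choose an embedding $\cF_P\to\Frac S_p$ over $A$. It sends $V_P$ into $\ft_p^*$.

Let $k$ be the algebraic closure of $\Q$ in $\cF_P$. Since $\Frac A$ is purely transcendental over $\Q$ and $\cF_P$ is finite and normal over $\Frac A$, the field $k$ is a finite Galois extension of $\Q$. The field $\Frac S_p$ is purely transcendental over $\Q_p$, so $k$ embeds in $\Q_p$. This holds for every $p$, so all primes split completely in $k$. By the Chebotarev density theorem, $k=\Q$.

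Consequently $\cF_P\otimes\Q_p$ is a domain. It is integral over $(\Frac A)\otimes\Q_p$, which embeds in $\Frac S_p$. Hence
\begin{equation}\label{inj}
\cF_P\otimes\Q_p\longrightarrow\Frac S_p\quad\text{is injective.}
\end{equation}
In particular $V_P\otimes\Q_p$ embeds in $\ft_p^*$, and $\dim V_P\leq r$. Products of split polynomials are split. So if we choose $P$ with $\dim V_P$ maximal, then $V=V_P$ and $\cF=\cF_P$. Thus $W$ is finite.

(a) The group $W_p$ fixes $A$ and permutes the roots of $P$. This gives a homomorphism $W_p\to W$. Let $\cF'\subset\cF$ be the fixed field of its image. Then $\cF'\otimes\Q_p$ is a free $(\Frac A)\otimes\Q_p$-module of rank $[\cF':\Frac A]$. By \eqref{inj} it embeds in $(\Frac S_p)^{W_p}=\Frac(A\otimes\Q_p)$, so this rank is one. Hence $W_p\to W$ is onto. If $a\in A$ has degree one, then $u-a$ is split, so $a\in V$. This shows that $(\ft_p^*)^{W_p}\subset V\otimes\Q_p$.

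(b) A basis of $V$ is algebraically independent by (a). The elements of $\Sym(V)^W$ lie in $\Frac A$ and are integral over $A$, so they lie in $A$.

(c) Put $\Pi_p=L_p^*\cap(V\otimes\Q_p)$, a $W$-stable $\Z_p$-lattice in $V\otimes\Q_p$. Let $\Pi_0\subset V$ be the lattice generated by the roots of $P$. It suffices to prove that $\Pi_p=\Pi_0\otimes\Z_p$ for almost all $p$, since then $\Pi=\bigcap_p(V\cap\Pi_p)$ has the required property.

Let $H_j\subset A$ be the image of $H^{2j}(BX;\Z)$, a finitely generated group. For almost all $p$ the coefficients of $P$ lie in $\bigoplus_jH_j\otimes\Z_p\subset\Sym(L_p^*)$. The roots of $P$ are then integral over the normal ring $\Sym(L_p^*)$, so $\Pi_0\subset\Pi_p$.

Conversely, for almost all $p$ we have
$$p\nmid d_1\cdots d_r\qquad\text{and}\qquad H_j\cap A'\subset\Sym(\Pi_0\otimes\Z_p)\ \text{ for all }j\leq|W|.$$
Let $p$ be such a prime and let $\lambda\in\Pi_p$. The coefficients of $\prod_{w\in W}(u-w\lambda)$ lie in $\Sym(L_p^*)^{W_p}$ and in $A'\otimes\Q_p$. By Theorem~\ref{known}(d), the coefficient of degree $j$ therefore lies in
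$$(H_j\otimes\Z_p)\cap(A'\otimes\Q_p)=(H_j\cap A')\otimes\Z_p.$$
So $\lambda$ is integral over $\Sym(\Pi_0\otimes\Z_p)$, and hence $\lambda\in\Pi_0\otimes\Z_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quotient}]
\emph{Construction of $q$, and part} (c). Let $L=\Hom(\Pi,\Z)$. Since $W$ is the image of a reflection group, $(W,L)$ is a finite $\Z$-reflection group. Let $\mathfrak n_p\subset\ft_p$ be the annihilator of $V$. Then $L_p/(L_p\cap\mathfrak n_p)=L\otimes\Z_p$.

By Proposition~\ref{global}(a), $\mathfrak n_p$ is $W_p$-stable and contains no nonzero fixed vector. The nontrivial irreducible summands of a reflection representation are pairwise non-isomorphic, so $\mathfrak n_p$ is a sum of some of them. Thus $(W,L\otimes\Q_p)$ is a direct factor of $(W_p,\ft_p)$. The irreducible summands of a rational reflection group are absolutely irreducible, so $\mathfrak n_p$ contains every summand which is not defined over $\Q$.

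Write $BX_p\simeq BH_p\times BZ$ as in Theorem~\ref{known}(c). Then $\mathfrak n_p$ corresponds to $Z$ together with a connected semisimple normal subgroup $N$ of $H$. With $BY_p=B(H/N)_p$ we obtain a fibration
\begin{equation}\label{fib}
BN_p\times BZ\longrightarrow BX_p\longrightarrow BY_p.
\end{equation}
On maximal tori it induces $L_p\cap\mathfrak n_p\to L_p\to L\otimes\Z_p$, and $Y_p$ has Weyl group $(W,L\otimes\Z_p)$.

We now descend the root data to $\Z$, as in the proof of \cite[Thm.~1.3]{AG09}. For a reflection $\sigma\in W$, the subgroup $\im(1-\sigma)$ has index at most two in $\ker(1+\sigma)\subset L$. So there is a unique group $\Z b_\sigma$ between the two whose $2$-completion is the submodule $\Z_2b_\sigma$ in the root datum of $Y_2$. This defines a $\Z$-root datum whose completion at every $p$ is the root datum of $Y_p$. Let $G$ be the corresponding compact connected Lie group, so that $H^*(BG;\Q)=A'$.

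By Theorem~\ref{known}(c), there are equivalences $BY_p\simeq BG_p$ inducing the identity on $L\otimes\Z_p$. The composites $BX_p\to BG_p$ all induce the inclusion $A'\subset A$ tensored with $\Q_p$. By Lemma~\ref{glue} they come from a map $q\colon BX\to BG$. If $G$ has rank $r$, then $\mathfrak n_p=0$ and the fiber in \eqref{fib} is contractible for all $p$. In that case $q$ is a homotopy equivalence.

\smallskip
\emph{Part} (a). Since $BX$ and $BG$ are simply connected, we may assume that the target group $H$ is connected. Let $f\colon BX\to BH$ be a map. By Theorem~\ref{known}(a), $f_p$ is covered on maximal tori by a linear map $\varphi_p\colon L_p\to L_H\otimes\Z_p$.

For $\mu\in L_H^*$, the polynomial $\prod_{w\in W_H}(u-w\mu)$ has coefficients in $H^*(BH;\Q)$. Its image under $f^*$ is split, with roots $\varphi_p^*(w\mu)$ at $p$. Hence $\varphi_p^*\mu\in V\otimes\Q_p$ for all $\mu$, so $\varphi_p$ vanishes on $L_p\cap\mathfrak n_p$. By Theorem~\ref{known}(b) applied to \eqref{fib}, $f_p$ factors uniquely through a map $g_p\colon BG_p\to BH_p$.

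The image of $f^*$ then lies in $A\cap(A'\otimes\Q_p)=A'$. So the $g_p$ are compatible with a single map $H^*(BH;\Q)\to A'$. By Lemma~\ref{glue} there is a unique class $g\in[BG,BH]$ with $gq\simeq f$.

\smallskip
\emph{Part} (b). Let $\pi\colon E\to BX$ be a smooth action on $M$. We may assume that $M$ is connected. If $M$ has odd dimension, the classes $\kappa_c$ lie in odd dimensions and vanish. So let $\dim M=2k>0$.

Let $E'\to E$ be the bundle associated to $T_\pi$ with fiber $SO(2k)/T^k$. The vertical tangent bundle of $\pi'\colon E'\to BX$ is a sum of complex line bundles $\ell_1,\dots,\ell_n$. The first $k$ of these split the pullback of $T_\pi$, and the others correspond to the positive roots of $SO(2k)$. For a polynomial $f\in\Q[x_1,\dots,x_n]$, put
$$I(f)=\pi'_!\,f\big(c_1(\ell_1),\dots,c_1(\ell_n)\big)\in A.$$
The product of the positive roots integrates along $E'\to E$ to the Euler characteristic of $SO(2k)/T^k$, which is nonzero. So every $\kappa_c$ is a value of $I$, and it suffices to show that $I$ takes values in $A'$.

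Extend $I$ linearly to $A[x_1,\dots,x_n]$. By Proposition~\ref{local}, and because $A$ is a domain, $I$ vanishes on the ideal $(P(x_1),\dots,P(x_n))$ for some split $P$. Fix one prime $p$, with $S$, $\widehat S$ and $\Lambda$ as above. Over $\Frac S$, a linear functional vanishing on this ideal is a combination of partial derivatives evaluated at tuples of roots of $P$. Clearing denominators, we get a finite sum
\begin{equation}\label{dist}
b\,I(f)=\sum_{\lambda,\alpha}b_{\lambda,\alpha}\,(\partial^\alpha f)(\lambda_1,\dots,\lambda_n),
\end{equation}
where $b\neq0$ and the $b_{\lambda,\alpha}$ lie in $S$, and each $\lambda_i\in V\subset\ft_p^*$ is a root of $P$. Both sides are continuous for the degree filtration. So \eqref{dist} holds in $\widehat S$ for all power series $f$.

For $m\in\Z^n$ let
$$f_m=\prod_{i=1}^n\frac{x_ie^{m_ix_i}}{1-e^{-x_i}}.$$
By the topological Riemann--Roch theorem, $I(f_m)$ is the Chern character of the $K$-theoretic pushforward of $\ell_1^{m_1}\otimes\dots\otimes\ell_n^{m_n}$ to $BX$. So $I(f_m)\in\Lambda$ by \eqref{ch}.

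Let $\cK_1\subset\Frac\widehat S$ be the field generated over $\Q_p$ by the $e^\lambda$, for $\lambda$ a root of $P$. Any derivative of $ue^{ju}/(1-e^{-u})$, with $j\in\Z$, evaluates at such a $\lambda$ to a rational function of $\lambda$ and $e^\lambda$. (For $\lambda=0$ the value is a rational number.) Therefore \eqref{dist} gives
$$I(f_m)\in\cK_1(y_1,\dots,y_r).$$
Each $e^\lambda$ has a power in $\Lambda$. So by Lemma~\ref{transc}(a), the $y_i$ are algebraically independent over the compositum of $\cK_1$ and $\Frac\Lambda$. This compositum contains $I(f_m)$, and it follows that $I(f_m)\in\cK_1$.

Hence $I(f_m)$ is annihilated by differentiation along every vector in $\mathfrak n_p$. Its homogeneous components thus lie in $\Sym(V\otimes\Q_p)$. They also lie in $A$, so they lie in $A\cap(A'\otimes\Q_p)=A'$. Finally, a homogeneous polynomial $f$ agrees with a $\Q$-linear combination of the $f_m$ modulo terms of higher degree. Since $I$ is homogeneous, we get $I(f)\in A'$.
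\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The implication (1)$\Rightarrow$(2) is the Peter--Weyl theorem, and (2)$\Rightarrow$(3) follows from the Serre spectral sequence. For (3)$\Rightarrow$(5), let $E$ be the flag bundle of the given vector bundle.

For (1)$\Rightarrow$(4), let $\xi$ be the vector bundle of a faithful complex representation, and take the sphere bundle $S(\xi\oplus\R)$. Its classes $\kappa_{ep_j}$, with $e$ the Euler class, are twice the Pontryagin classes of $\xi$. The Chern classes of $\xi$ are integral over the Pontryagin classes, so (4) holds.

Now assume (4) or (5). Let $X_1$ be the identity component of $X$, and apply the preceding results to $X_1$. The ring $A=H^*(BX_1;\Q)$ is finite over $H^*(BX;\Q)=A^{\pi_0X}$. We claim that $\dim V=r$.

In case (4), restrict the action to $X_1$. By Theorem~\ref{quotient}(b), $A$ is finite over $A'$, and the claim follows.

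In case (5), let $E_1$ be the pullback of $E$ to $BX_1$, a finite regular cover of $E$. The kernel of $A\to H^*(E_1;\Q)$ is a $\pi_0X$-stable ideal containing no nonzero invariant. It is therefore zero, as one sees by taking norms. So $H^{\mathrm{even}}(E_1;\Q)$ has a prime ideal lying over $0\subset A$. The quotient by this ideal is a domain, finite over $A$, and we embed it in the algebraic closure of $\Frac A$. By Proposition~\ref{local}, applied to the relevant component of $E_1$, the image of $H^2(E_1;\Q)$ lies in $V$. Since $H^*(E_1;\Q)$ is finite over the subring generated by $H^2(E_1;\Q)$, the ring $A$ is integral over $\Sym(V)$. This proves the claim.

By Theorem~\ref{quotient}(c) we now have $BX_1\simeq BG$. If $T$ is a maximal torus of $G$, the homotopy fiber of $BT\to BX$ is a finite disjoint union of copies of $G/T$. So $X$ has a maximal torus, and $X$ is Lie by \cite[Thm.~1.3]{AG09}.
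\end{proof}

\begin{proof}[Proof of Corollary~\ref{none}]
By Theorem~\ref{quotient} it suffices to show that $G$ is trivial. In the first case, part (c) of that theorem shows that $G$ has rank $0$ or $r$, and that rank $r$ is impossible. In the second case, the Weyl groups at $p=2$ and $p=23$ are
$$W_{A_4B_4B_5B_8B_8E_8A_{12}B_{14}}\times G_{24}\qquad\text{and}\qquad W_{D_4A_5D_8D_8B_{10}A_{13}D_{16}}\times G(24,24,2).$$
They have no nonzero fixed vectors and no irreducible factor in common.
\end{proof}

\begin{rem}
The arithmetic is already visible in rank one. Let $X$ be a loop structure on $S^3$ and let $c$ generate $H^4(BX;\Z)$. At the prime $p$ we have $c=\varepsilon_py^2$ with $\varepsilon_p\in\Z_p^\times$, and the square classes of the $\varepsilon_p$ are Rector's invariants. We have $V\neq0$ exactly when $u^2-ac$ is split for some $a\in\Q^\times$, that is, when $a\varepsilon_p$ is a square in $\Q_p$ for all $p$. All valuations of such an $a$ are even, so we may take $a=\pm1$. This is the criterion of \cite{Re71,Mc78} for $X$ to have a maximal torus.
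\end{rem}

\begin{rem}
The classes $\kappa_c$ can vanish for a faithful action, and they do vanish for a free action of a nontrivial connected group. Our method gives no information about such actions. In particular we do not know whether, for a finite loop space which is not Lie, the universal fibration $X\to EX\to BX$ can be fiber homotopy equivalent to a smooth bundle with the manifold of \cite{BKNP} as fiber.
\end{rem}

\end{document}
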